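# A sharp Hausdorff–Young inequality for homogeneous functions and the isoperimetric problem for Fourier mean bodies

Claude

*Autonomous unpublished manuscript*

**Abstract.** Langharst, Manui and Zvavitch proved that, among convex bodies $K\subset\mathbb R^n$ of given volume, ellipsoids maximize the volume of the Fourier mean body $F_pK$, provided that $0<p\le1$ and $n/p$ is an integer. We prove this for every real $0<p\le n/2$, with the equality cases. For $n/2<p<n$ we prove it up to a factor $15(1+n-p)$, and we show that the exact inequality fails for $p$ near $n$ in high dimensions. The main tool is a new sharp inequality for Fourier transforms of homogeneous functions. It also settles the problem of Koldobsky, Paouris and Zymonopoulou on the volume of $k$-intersection bodies, and gives the $L_q$ Blaschke–Santaló inequality for all $-1<q<0$.

## 1. Introduction

Throughout, $n\ge2$, $B$ is the Euclidean unit ball, $S=S^{n-1}$, and $\sigma$ is the uniform probability measure on $S$. We write $\|\cdot\|_r$ for the norm of $L^r(S,\sigma)$ and $\|\cdot\|_{L^r}$ for that of $L^r(\mathbb R^n)$. Put $\omega_a=\pi^{a/2}/\Gamma(1+a/2)$. The radial function $\rho_M$ of a star-shaped set $M$ is extended homogeneously with degree $-1$. The volume $|M|$ satisfies
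$$\|\rho_M^a\|_{n/a}=(|M|/\omega_n)^{a/n},\qquad 0<a\le n.\tag{1}$$
Our Fourier transform is $\hat h(\xi)=\int h(x)e^{-2\pi i\langle x,\xi\rangle}dx$.

Langharst, Manui and Zvavitch [LMZ] defined the *Fourier $p$th mean body* of a convex body $K$ by
$$\rho_{F_pK}(\theta)^p=\frac p{|K|}\int_0^\infty|\widehat{\chi_K}(t\theta)|^2t^{p-1}dt .$$
Their Fourier convention dilates this set by $2\pi$, which does not affect any comparison below. The functional
$$\Phi_p(K)=|K|^{1-n/p}\,|F_pK|$$
is affine invariant, and $\Phi_n\equiv1$ by Plancherel's theorem.

### Previously known results

**Fourier mean bodies.** The range $0<p\le 1$ of the convexity theorem in [LMZ] is already optimal. Their isoperimetric theorem [LMZ, §1.4] states that
$$\Phi_p(K)\le\Phi_p(B)\tag{2}$$
when $0<p\le1$ **and** $n/p\in\mathbb N$, with equality only for ellipsoids. They ask whether (2) can hold for any $p>1$.

**The $L_q$ Blaschke–Santaló inequality.** For a star body $M$ and $q>-1$, $q\ne0$, let
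$$\rho_{\Gamma_q^\circ M}(\theta)=\Big(\frac1{|M|}\int_M|\langle x,\theta\rangle|^qdx\Big)^{-1/q}.$$
The inequality
$$|M|\,|\Gamma_q^\circ M|\le|B|\,|\Gamma_q^\circ B|\tag{3}$$
is due to Lutwak and Zhang [LZ] for $q\ge1$. Adamczak, Paouris, Pivovarov and Simanjuntak [APPS] proved it for $0<q<1$, and for $-1<q<0$ when $n/|q|\in\mathbb N$. This is the source of the integrality condition in (2). The recent moment inequalities of [PPS] also concern integer exponents.

**$p$-intersection bodies.** For origin-symmetric star bodies $L,M$ and $0<p<n$, one writes $L=I_pM$ if
$$\rho_L^p=\tfrac p{n-p}\,\widehat{\rho_M^{n-p}}.$$
For an integer $p=k$ this is Koldobsky's $k$-intersection body [K]. It is characterized by $\mathrm{vol}_k(L\cap H)=\mathrm{vol}_{n-k}(M\cap H^\perp)$ for all $k$-dimensional subspaces $H$.

Busemann's intersection inequality [Bu] says that centered ellipsoids maximize $|I_1M|$ for given $|M|$. Koldobsky, Paouris and Zymonopoulou [KPZ] asked for the analogue for $I_k$ and obtained non-sharp bounds. Yaskin [Y] modified and extended their conjecture, proved it for bodies close to the ball, and improved the general bound for $k$ proportional to $n$.

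### New results

**Theorem 1.** *For every real $0<p\le n/2$ and every convex body $K\subset\mathbb R^n$,*
$$\Phi_p(K)\le\Phi_p(B),$$
*with equality if and only if $K$ is an ellipsoid.*

**Theorem 2.**

*(a) If $n/2<p<n$, then $\Phi_p(K)\le15(1+n-p)\,\Phi_p(B)$ for every convex body $K\subset\mathbb R^n$.*

*(b) There is $n_0$ such that $\Phi_p([-\frac12,\frac12]^n)>\Phi_p(B)$ whenever $n\ge n_0$ and $n-\frac1{15}\le p<n$.*

Thus (2) does not extend to all $0<p<n$. In that whole range, however, the ball maximizes the volume radius of $F_pK$ up to a factor $1+O(\frac{\log n}{n})$. We do not determine the exact set of $p\in(n/2,n)$ for which (2) holds.

We now state the underlying analytic result. For $f\in L^1(S)$ and $0<\operatorname{Re}z<n$, let
$$E_zf(x)=|x|^{-z}f(x/|x|).$$
This function is locally integrable and defines a tempered distribution. Put
$$G(a)=\int_0^\infty e^{-\pi t^2}t^{a-1}dt=\frac1{a\,\omega_a},\qquad c_p=\frac{G(p)}{G(n-p)}=\frac{(n-p)\,\omega_{n-p}}{p\,\omega_p}.$$
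Define $T_pf$ by
$$\widehat{E_{n-p}f}=c_p\,E_p(T_pf).$$
The normalization gives $T_p1=1$.

**Theorem 3.** *Let $0<p<n/2$. For every complex-valued $f\in L^{n/(n-p)}(S)$, the transform $T_pf$ is a function, and*
$$\|T_pf\|_{n/p}\le\|f\|_{n/(n-p)}.\tag{4}$$
*Equality holds if and only if $f(\theta)=c|A\theta|^{p-n}$ almost everywhere, for some $c\in\mathbb C$ and $A\in GL_n(\mathbb R)$.*

For even $f$, two cases of (4) are classical. The case $p=1$ is Busemann's inequality. The case $n=2$ becomes, after doubling angles, Lieb's sharp Hardy–Littlewood–Sobolev inequality on the circle [L1].

**Corollary 4.** *Let $M$ be an origin-symmetric star body for which $I_pM$ exists. If $0<p<n/2$, then*
$$\Big(\frac{|I_pM|}{\omega_n}\Big)^{p}\le\Big(\frac{\omega_{n-p}}{\omega_p}\Big)^n\Big(\frac{|M|}{\omega_n}\Big)^{n-p}.$$
*If $n/2<p<n$, the reverse inequality holds. In both cases equality holds exactly for centered ellipsoids.*

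**Corollary 5.** *For every $-1<q<0$, inequality (3) holds for all star bodies $M$, with equality exactly for centered ellipsoids. Moreover, the polar mean zonoid of a convex body $K$, given by*
$$\rho_{Z_q^\circ K}(\theta)^{-q}=|K|^{-2}\int_K\int_K|\langle x-y,\theta\rangle|^q\,dx\,dy,$$
*satisfies $|K||Z_q^\circ K|\le|B||Z_q^\circ B|$, with equality exactly for ellipsoids.*

The last statement answers a second question from [LMZ, §1.4].

**Method.** We write a homogeneous function as a superposition of dilates of a function whose modulus is equimeasurable with a Gaussian. Superpositions of this kind are standard in geometric tomography [K]. The bilinear form of $T_p$ then becomes $\int_{\mathbb R}e^{\beta s}b(s)\,ds$, where $\beta=n/2-p$ and $s$ is the logarithm of the dilation factor.

The Babenko–Beckner inequality bounds $b(s)$ sharply, but only for $s\ge0$. The new step is the decomposition
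$$e^{\beta s}=e^{-\beta|s|}+2\sinh(\beta s)\,\mathbf 1_{\{s>0\}}.\tag{5}$$
The second term is nonnegative and supported where that bound applies. The first term is positive definite, so its contribution can be bounded sharply in $L^2$.

## 2. Preliminaries

We use the following known results.

**(A) The sharp Hausdorff–Young inequality** (Babenko and Beckner [Be]; equality cases by Lieb [L2]). Let $1<r<2$ and $1/r+1/q=1$. Then
$$\|\hat h\|_{L^q}\le\big(r^{1/r}q^{-1/q}\big)^{n/2}\|h\|_{L^r}.$$
Equality holds only if $h(x)=c\exp(-\langle Qx,x\rangle+v\cdot x)$ almost everywhere, with $c\in\mathbb C$, $v\in\mathbb C^n$ and $Q$ real positive definite.

**(B) The Haddad–Ludwig inequality** ([HL]; see also [LMZ, §1.4]). Let $g_K(x)=|K\cap(K+x)|$. The radial mean body $R_\alpha K$ of Gardner and Zhang is given by
$$\rho_{R_\alpha K}(\theta)^\alpha=\frac\alpha{|K|}\int_0^\infty g_K(t\theta)t^{\alpha-1}dt.$$
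For a convex body $K$ and $0<\alpha<n$, one has $|R_\alpha K|/|K|\le|R_\alpha B|/|B|$. Equality holds if and only if $K$ is an ellipsoid.

**(C) Bochner's formula** [SW, Ch. IV, Theorem 4.1]. For a spherical harmonic $Y$ of degree $k$ and $0<p<n$,
$$\widehat{E_{n-p}Y}=i^{-k}\pi^{n/2-p}\frac{\Gamma((k+p)/2)}{\Gamma((k+n-p)/2)}\,E_pY.$$
In particular, $T_{n/2}$ is unitary on $L^2(S)$. So (4) holds, with equality, at $p=n/2$.

**(D) The cosine transform** [K, Corollary 3.15]. If $0<p<1$ and $f$ is even and continuous, then
$$\int_S|\langle u,\theta\rangle|^{-p}f(u)\,d\sigma(u)=a_{n,p}\,T_pf(\theta),$$
where $a_{n,p}>0$ depends only on $n$ and $p$.

For a function $h$ on $\mathbb R^n$, put
$$\mathcal M_zh(x)=\int_0^\infty h(tx)\,t^{z-1}dt.$$
This function is homogeneous of degree $-z$. We need the following standard fact.

**Lemma 6.** *Let $h\in L^1\cap L^\infty(\mathbb R^n)$ and $0<p=\operatorname{Re}z<n$. Assume that $p<n/2$ or that $\hat h\in L^1$. Then $\mathcal M_{n-p}|h|$ and $\mathcal M_p|\hat h|$ are integrable on $S$, and*
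$$\widehat{\mathcal M_{n-z}h}=\mathcal M_z\hat h$$
*as tempered distributions.*

*Proof.* Clearly $\int|h(x)||x|^{-p}dx<\infty$. We also have $\int|\hat h(\xi)||\xi|^{p-n}d\xi<\infty$. Near the origin this holds because $\hat h$ is bounded. At infinity it is immediate if $\hat h\in L^1$. If $p<n/2$, it follows from $\hat h\in L^2$ and Cauchy–Schwarz.

In polar coordinates, these two bounds are the integrability claims. By homogeneity, $\mathcal M_{n-p}|h|$ and $\mathcal M_p|\hat h|$ are then integrable against the modulus of any Schwartz function. Hence, for a Schwartz function $\eta$, Fubini's theorem gives
$$\int(\mathcal M_{n-z}h)\,\hat\eta=\int_0^\infty t^{-z-1}\int\hat h(\xi/t)\,\eta(\xi)\,d\xi\,dt=\int(\mathcal M_z\hat h)\,\eta.\qquad\square$$

## 3. Proof of Theorem 3

We prove the inequality for complex degrees of homogeneity, since Theorem 2(a) needs them.

**Proposition 7.** *Let $z=p+i\tau$ with $0<p<n/2$ and $\tau\in\mathbb R$. For every $f\in L^{n/(n-p)}(S)$ there is $u\in L^{n/p}(S)$ such that*
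$$\widehat{E_{n-z}f}=E_zu,\qquad\|u\|_{n/p}\le c_p\|f\|_{n/(n-p)}.$$

*Proof.* Put $r=n/(n-p)$ and $\beta=n/2-p>0$. The exponent conjugate to $r$ is $n/p$. We may assume $\|f\|_r=1$.

On $L^2(\mathbb R^n)$, define a strongly continuous unitary group and a bilinear form by
$$V_sh(x)=e^{(n/2-i\tau)s}h(e^sx),\qquad[h,k]=\int\hat h(\xi)k(\xi)\,d\xi .$$
We have $\widehat{V_sh}(\xi)=e^{(-n/2-i\tau)s}\hat h(e^{-s}\xi)$. A change of variables and Plancherel's theorem therefore give
$$[V_sh,k]=[h,V_sk],\qquad|[h,k]|\le\|h\|_{L^2}\|k\|_{L^2}.\tag{6}$$

**Step 1. Gaussian lifts.** Let $F=E_{n-z}f$, and define
$$N(x)=|F(x)|^{-1/(n-p)},\qquad\varphi(x)=\operatorname{sgn}F(x)\,e^{-\pi N(x)^2}.$$
Here $\operatorname{sgn}w=w/|w|$. Where $F=0$ we put $N=\infty$ and $\varphi=0$.

The function $N$ is homogeneous of degree one, and
$$|\{N\le t\}|=\omega_nt^n\int_S|f|^rd\sigma=\omega_nt^n.$$
So $N$ has the same distribution as $|x|$, and
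$$\int e^{-\pi aN(x)^2}dx=a^{-n/2}\qquad(a>0).\tag{7}$$
In particular, $\varphi\in L^1\cap L^\infty$.

Since $\operatorname{sgn}F(tx)=t^{i\tau}\operatorname{sgn}F(x)$, we have
$$V_s\varphi=e^{ns/2}\,\operatorname{sgn}F\;e^{-\pi e^{2s}N^2}.\tag{8}$$
The substitution $t=e^s$ gives the pointwise identity
$$\mathcal M_{n-z}\varphi=\int_{\mathbb R}e^{\beta s}V_s\varphi\,ds=G(n-p)\,E_{n-z}f.\tag{9}$$
By (7) and (8),
$$\int V_a\varphi\,\overline{V_c\varphi}\,dx=b_0(a-c),\qquad\text{where }\ b_0(s)=(2\cosh s)^{-n/2}.\tag{10}$$

Let $H$ be the restriction of $\mathcal M_z\hat\varphi$ to $S$. By Lemma 6 and (9), $H\in L^1(S)$ and $\widehat{E_{n-z}f}=E_zH/G(n-p)$. It remains to prove that $\|H\|_{n/p}\le G(p)$.

Take any $g$ with $\|g\|_r=1$, and construct $\psi$ from $g$ exactly as $\varphi$ was constructed from $f$. Then (7)–(10) hold for $\psi$ as well. Put
$$b(s)=[\varphi,V_s\psi].$$

**Step 2. A pointwise bound for $s>0$.** The exponents
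$$q_s=1+e^{2s}>2,\qquad r_s=1+e^{-2s}$$
are conjugate, and $r_se^{2s}=q_s$. By (7) and (8),
$$\|\varphi\|_{L^{r_s}}=r_s^{-n/(2r_s)},\qquad\|V_s\psi\|_{L^{r_s}}=e^{ns/2}q_s^{-n/(2r_s)}.$$
Thus (A) gives $\|\hat\varphi\|_{L^{q_s}}\le q_s^{-n/(2q_s)}$. By Hölder's inequality,
$$|b(s)|\le\int|\hat\varphi|\,|V_s\psi|\le\|\hat\varphi\|_{L^{q_s}}\|V_s\psi\|_{L^{r_s}}\le e^{ns/2}q_s^{-n/2}=b_0(s).\tag{11}$$

**Step 3. An averaged bound.** Define the $L^2$-valued integrals
$$\varphi_+=\int_0^\infty e^{-\beta a}V_a\varphi\,da,\qquad\psi_-=\int_0^\infty e^{-\beta c}V_{-c}\psi\,dc .$$
For every bounded continuous function $w$,
$$\int_0^\infty\!\!\int_0^\infty e^{-\beta(a+c)}w(a-c)\,da\,dc=\frac1{2\beta}\int_{\mathbb R}e^{-\beta|s|}w(s)\,ds.$$
By (6), $[V_a\varphi,V_{-c}\psi]=b(a-c)$. Therefore
$$[\varphi_+,\psi_-]=\frac1{2\beta}\int_{\mathbb R}e^{-\beta|s|}b(s)\,ds.$$
In the same way, (10) and the evenness of $b_0$ give
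$$\|\varphi_+\|_{L^2}^2=\|\psi_-\|_{L^2}^2=\frac1{2\beta}\int_{\mathbb R}e^{-\beta|s|}b_0(s)\,ds.$$
The inequality in (6) now yields
$$\Big|\int_{\mathbb R}e^{-\beta|s|}b(s)\,ds\Big|\le\int_{\mathbb R}e^{-\beta|s|}b_0(s)\,ds.\tag{12}$$

**Step 4. Conclusion.** A beta integral gives
$$\int_{\mathbb R}e^{\beta s}b_0(s)\,ds=\frac{\Gamma(\frac p2)\Gamma(\frac{n-p}2)}{2\Gamma(\frac n2)}=n\omega_n\,G(n-p)\,G(p).\tag{13}$$
The double integral $\int_{\mathbb R}e^{\beta s}\int|\hat\varphi||V_s\psi|\,d\xi\,ds$ is finite. For $s>0$ this follows from (11) and (13). For $s\le0$, the inner integral is at most $\|\varphi\|_{L^2}\|\psi\|_{L^2}$, and $\beta>0$.

We may therefore use Fubini's theorem, identity (9) for $\psi$, and polar coordinates to obtain
$$\int_{\mathbb R}e^{\beta s}b(s)\,ds=G(n-p)\int\hat\varphi\;E_{n-z}g\;d\xi=n\omega_n\,G(n-p)\int_SHg\,d\sigma.\tag{14}$$
All these integrals converge absolutely. On the other hand, (5), (11) and (12) give
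$$\begin{aligned}\Big|\int_{\mathbb R}e^{\beta s}b(s)\,ds\Big|&\le\int_{\mathbb R}e^{-\beta|s|}b_0(s)\,ds+2\int_0^\infty\sinh(\beta s)\,|b(s)|\,ds\\&\le\int_{\mathbb R}e^{\beta s}b_0(s)\,ds.\end{aligned}\tag{15}$$
Combining (13)–(15), we get $|\int_SHg\,d\sigma|\le G(p)$ for every $g$ with $\|g\|_r=1$. By duality, $\|H\|_{n/p}\le G(p)$. $\square$

*Proof of Theorem 3.* Inequality (4) is the case $\tau=0$ of Proposition 7.

Suppose that equality holds and $\|f\|_r=1$. Choose $g$ with $\|g\|_r=1$ and $\int_SHg\,d\sigma=\|H\|_{n/p}=G(p)$. Then equality holds throughout (15), so $|b(s)|=b_0(s)$ for almost every $s>0$. For such an $s$, (11) shows that $\varphi$ is an extremizer in (A) with exponent $r_s\in(1,2)$.

Hence there are $c\ne0$, $Q$ and $v$ as in (A) such that, for almost every $\theta\in S$,
$$\operatorname{sgn}f(\theta)\,e^{-\pi t^2N(\theta)^2}=c\exp\big(-t^2\langle Q\theta,\theta\rangle+t\,v\cdot\theta\big).$$
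This holds for almost every $t>0$, and then for all $t>0$ by continuity. The right side does not vanish, so $f(\theta)\ne0$. Letting $t\to0$ gives $\operatorname{sgn}f(\theta)=c$. Comparing logarithmic derivatives in $t$ gives $v\cdot\theta=0$ and $\pi N(\theta)^2=\langle Q\theta,\theta\rangle$. Thus $f(\theta)=c|A\theta|^{p-n}$ with $A=(Q/\pi)^{1/2}$.

Conversely, let $f(\theta)=|A\theta|^{p-n}$. After multiplying $f$ by a constant we may assume $|\det A|=1$. A linear change of variables gives $T_pf(\theta)=|A^{-\mathsf T}\theta|^{-p}$. By (1), both sides of (4) equal $1$. $\square$

## 4. The sharp geometric inequalities

*Proof of Theorem 1.* The covariogram $g_K=\chi_K*\chi_{-K}$ belongs to $L^1\cap L^\infty$, and $\widehat{g_K}=|\widehat{\chi_K}|^2\in L^1$. Lemma 6 with $h=g_K$ gives the identity of [LMZ],
$$\rho_{F_pK}^p=\frac{\omega_{n-p}}{\omega_p}\,T_p\big(\rho_{R_{n-p}K}^{n-p}\big)\quad\text{almost everywhere on }S.$$
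By affine invariance, assume $|K|=\omega_n$. Apply Theorem 3 if $p<n/2$, or (C) if $p=n/2$, and then apply (B). Using (1), we obtain
$$\begin{aligned}\Big(\frac{|F_pK|}{\omega_n}\Big)^{p/n}&\le\frac{\omega_{n-p}}{\omega_p}\Big(\frac{|R_{n-p}K|}{\omega_n}\Big)^{(n-p)/n}\\&\le\frac{\omega_{n-p}}{\omega_p}\Big(\frac{|R_{n-p}B|}{\omega_n}\Big)^{(n-p)/n}=\Big(\frac{|F_pB|}{\omega_n}\Big)^{p/n}.\end{aligned}$$
The last equality holds because $R_{n-p}B$ is a ball and $T_p1=1$. This proves (2).

Equality in (2) forces equality in (B), so $K$ is an ellipsoid. Conversely, ellipsoids give equality by affine invariance. $\square$

*Proof of Corollary 4.* On $S$ we have $\rho_{I_pM}^p=\frac{\omega_{n-p}}{\omega_p}T_p(\rho_M^{n-p})$. For $p<n/2$, the inequality and its equality cases follow from Theorem 3 and (1).

For $p>n/2$, put $L=I_pM$. Fourier inversion gives $M=I_{n-p}L$, and we apply the first case to $L$. Equality holds exactly when $L$ is a centered ellipsoid. By the last paragraph of Section 3, this happens exactly when $M$ is one. $\square$

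*Proof of Corollary 5.* Put $p=-q\in(0,1)$, so that $p<n/2$. Let $f=\rho_M^{n-p}$ and $f_e(\theta)=\frac12(f(\theta)+f(-\theta))$. Polar coordinates and (D) give
$$\rho_{\Gamma_{-p}^\circ M}^p=\frac{C}{|M|}\,T_pf_e,$$
where $C>0$ depends only on $n$ and $p$. By Theorem 3 and (1),
$$\Big(\frac{|\Gamma_{-p}^\circ M|}{\omega_n}\Big)^{p/n}\le\frac C{|M|}\|f_e\|_{n/(n-p)}\le\frac C{|M|}\|f\|_{n/(n-p)}=\frac C{\omega_n}\Big(\frac{|M|}{\omega_n}\Big)^{-p/n}.$$
Equality holds throughout for $M=B$, which proves (3).

By strict convexity of $L^{n/(n-p)}$, the second inequality is an equality exactly when $f$ is even. In that case, by Theorem 3, the first is an equality exactly when $M$ is a centered ellipsoid.

For the second statement, write the double integral in terms of $g_K$ and use polar coordinates and (D). This gives
$$\rho_{Z_{-p}^\circ K}^p=\frac{C}{|K|}\,T_p\big(\rho_{R_{n-p}K}^{n-p}\big)=\frac{C'}{|K|}\,\rho_{F_pK}^p ,$$
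with $C'>0$ depending only on $n$ and $p$. So $|K||Z_{-p}^\circ K|$ is a constant multiple of $\Phi_p(K)$, and Theorem 1 applies. $\square$

## 5. The range $n/2<p<n$

Put $\lambda=n-p$. For $x\ge0$ define
$$D(x)=\frac{\omega_x^2}{\omega_{2x}}=\frac{\Gamma(1+x)}{\Gamma(1+x/2)^2},\qquad d(x)=\frac2\pi\int_0^{\pi/2}\cos^xt\,dt .$$
The duplication formula gives $D(x)=2^xd(x)$.

The set $F_pB$ is a ball. Its radius is computed in [LMZ, §3.2] from the Weber–Schafheitlin integral. In our normalization,
$$\rho_{F_pB}^p=\frac{\omega_{2n-p}}{\omega_n\,\omega_p}\,D(\lambda).\tag{16}$$

### Proof of Theorem 2(a)

Assume that $|K|=\omega_n$ and that the origin is interior to $K$. Let $z=p/2+i\tau$, so that $0<\operatorname{Re}z<n/2$. Then
$$\mathcal M_{n-z}\chi_K=\frac{\rho_K^{n-z}}{n-z},\qquad\|\rho_K^{n-z}\|_{n/(n-p/2)}=1.$$
Lemma 6 and Proposition 7 give
$$\|\mathcal M_z\widehat{\chi_K}\|_{2n/p}\le\frac{c_{p/2}}{|n-z|}.$$

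By Lemma 6, the function $s\mapsto e^{ps/2}\widehat{\chi_K}(e^s\theta)$ is integrable on $\mathbb R$ for almost every $\theta$. For these $\theta$, Plancherel's theorem gives
$$\int_0^\infty|\widehat{\chi_K}(t\theta)|^2t^{p-1}dt=\frac1{2\pi}\int_{\mathbb R}|\mathcal M_{p/2+i\tau}\widehat{\chi_K}(\theta)|^2d\tau .$$
By Minkowski's integral inequality in $L^{n/p}(S)$,
$$\|\rho_{F_pK}^p\|_{n/p}\le\frac{p\,c_{p/2}^2}{2\pi\omega_n}\int_{\mathbb R}\frac{d\tau}{(n-p/2)^2+\tau^2}=\frac{2n-p}{p\,\omega_n}\Big(\frac{\omega_{n-p/2}}{\omega_{p/2}}\Big)^2.$$
Divide by (16) and use $n-p/2=p/2+\lambda$. The powers of $2$ cancel, and
$$\Big(\frac{\Phi_p(K)}{\Phi_p(B)}\Big)^{p/n}\le\frac{2n-p}p\cdot\frac{D(p/2+\lambda)}{D(p/2)D(\lambda)}=\frac{2n-p}p\cdot\frac{d(p/2+\lambda)}{d(p/2)\,d(\lambda)}.$$

The function $d$ is decreasing. So $d(p/2+\lambda)\le d(p/2)$, and
$$d(\lambda)^2\ge d(\lambda)d(\lambda+1)=\frac2{\pi(1+\lambda)}.$$
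Since $p>n/2$, we have $(2n-p)/p<3$ and $n/p<2$. Hence
$$\frac{\Phi_p(K)}{\Phi_p(B)}\le\Big(3\sqrt{\tfrac\pi2(1+\lambda)}\Big)^{n/p}\le\frac{9\pi}2(1+\lambda)<15(1+\lambda).\qquad\square$$

### Proof of Theorem 2(b)

All $o(1)$ terms below refer to $n\to\infty$ and are uniform in $0<\lambda\le\frac1{15}$.

**The ball.** By (16), $\Phi_p(B)^{p/n}=\omega_n^{-2\lambda/n}D(\lambda)\,\omega_{n+\lambda}/\omega_{n-\lambda}$. Therefore
$$\frac p{n\lambda}\log\Phi_p(B)=\frac2n\log\Gamma\Big(1+\frac n2\Big)-\frac1\lambda\log\frac{\Gamma(1+\frac{n+\lambda}2)}{\Gamma(1+\frac{n-\lambda}2)}+\frac{\log D(\lambda)}\lambda .$$
By Stirling's formula, the first term is $\log(n/2)-1+o(1)$. By the mean value theorem, the subtracted term is $\log(n/2)+o(1)$.

The quantity $\log D(\lambda)$ is the second difference of $\log\Gamma$ at the points $1$, $1+\lambda/2$, $1+\lambda$. Since $(\log\Gamma)''\le\pi^2/6$ on $[1,\infty)$, it is at most $\pi^2\lambda^2/24$. Hence
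$$\frac p{n\lambda}\log\Phi_p(B)\le-1+\frac{\pi^2}{360}+o(1).\tag{17}$$

**The cube.** Let $C_n=[-\frac12,\frac12]^n$, and let $X$ be a random vector with density $|\widehat{\chi_{C_n}}|^2$. Its coordinates are independent with density $(\sin\pi t/\pi t)^2$. In particular, $\mathbb E\cos(\pi uX_1)=(1-u/2)_+$ for $u\ge0$.

The variables $Y_i=\log(1+\pi^2X_i^2)$ have finite moments of all orders. From the identity $\log(1+y^2)=2\int_0^\infty e^{-u}(1-\cos uy)\,\frac{du}u$ we get
$$\mathbb EY_1=\int_0^\infty e^{-u}\min\{1,2/u\}\,du=1-e^{-2}\int_0^\infty\frac{ve^{-v}}{v+2}\,dv\le1-\frac1{4e^2}<\frac{29}{30}.$$
Here we used Jensen's inequality for the probability density $ve^{-v}$, whose mean is $2$.

Put $h=29/30$, and consider the star body
$$L=\Big\{\xi:\ \sum_{i=1}^n\log(1+\pi^2\xi_i^2)\le nh\Big\}.$$
The function $\prod_i(1+\pi^2\xi_i^2)^{-1}$ has integral $1$ and is at least $e^{-nh}$ on $L$. So $|L|\le e^{nh}$.

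Since $\log2<h$, the body $L$ contains $[-1/\pi,1/\pi]^n$. Consequently
$$\log_+\frac1{\rho_L(X)}\le\mathbf 1_{\{X\notin L\}}\max_iY_i .$$
Because $\mathbb EY_1<h$, Chebyshev's inequality gives $\mathbb P(X\notin L)=O(1/n)$. By Hölder's inequality,
$$\varepsilon_n:=\mathbb E\log_+\frac1{\rho_L(X)}\le(n\,\mathbb EY_1^4)^{1/4}\,\mathbb P(X\notin L)^{3/4}=O(n^{-1/2}).$$

Now use Jensen's inequality, polar coordinates and Hölder's inequality:
$$e^{-\lambda\varepsilon_n}\le\mathbb E\rho_L(X)^\lambda=\frac{n\omega_n}p\int_S\rho_L^\lambda\,\rho_{F_pC_n}^p\,d\sigma\le\frac np\,|L|^{\lambda/n}\,|F_pC_n|^{p/n}.$$
Since $|C_n|=1$, it follows that
$$\frac p{n\lambda}\log\Phi_p(C_n)\ge-h-\varepsilon_n+\frac1\lambda\log\Big(1-\frac\lambda n\Big)=-1+\frac1{30}+o(1).\tag{18}$$
As $\pi^2/360<1/30$, (17) and (18) give $\Phi_p(C_n)>\Phi_p(B)$ for all large $n$ and all $0<\lambda\le\frac1{15}$. $\square$

## References

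[APPS] R. Adamczak, G. Paouris, P. Pivovarov, P. Simanjuntak, *From intersection bodies to dual centroid bodies: a stochastic approach to isoperimetry*, J. Eur. Math. Soc.

[Be] W. Beckner, *Inequalities in Fourier analysis*, Ann. of Math. 102 (1975), 159–182.

[Bu] H. Busemann, *Volume in terms of concurrent cross-sections*, Pacific J. Math. 3 (1953), 1–12.

[HL] J. Haddad, M. Ludwig, *Affine Hardy–Littlewood–Sobolev inequalities*, arXiv:2212.12194.

[K] A. Koldobsky, *Fourier Analysis in Convex Geometry*, Amer. Math. Soc., 2005.

[KPZ] A. Koldobsky, G. Paouris, M. Zymonopoulou, *Isomorphic properties of intersection bodies*, J. Funct. Anal. 261 (2011); arXiv:1105.2629.

[LMZ] D. Langharst, A. Manui, A. Zvavitch, *On the Fourier mean bodies of a convex body*, arXiv:2601.20117.

[L1] E. H. Lieb, *Sharp constants in the Hardy–Littlewood–Sobolev and related inequalities*, Ann. of Math. 118 (1983), 349–374.

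[L2] E. H. Lieb, *Gaussian kernels have only Gaussian maximizers*, Invent. Math. 102 (1990), 179–208.

[LZ] E. Lutwak, G. Zhang, *Blaschke–Santaló inequalities*, J. Differential Geom. 47 (1997), 1–16.

[PPS] G. Paouris, P. Pivovarov, P. Simanjuntak, *Empirical dual volumes*, arXiv:2608.06081.

[SW] E. M. Stein, G. Weiss, *Introduction to Fourier Analysis on Euclidean Spaces*, Princeton Univ. Press, 1971.

[Y] V. Yaskin, *On a generalization of Busemann's intersection inequality*, arXiv:2208.03882.
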